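# Beyond the square-root barrier for irrational odd zeta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at least $c\,s^{2/3}/(\log s)^{1/3}$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$ are irrational. The best previous bound was $s^{1/2+o(1)}$. We also prove that, for large $s$, the interval $(s,\,s+Cs^{2/3}(\log s)^{1/3}]$ contains an odd integer at which $\zeta$ is irrational. Both results extend to the even values of the Dirichlet beta function, and to all Dirichlet $L$-functions over any number field.

## 1. Introduction

Apéry-like series, such as those evaluated in terms of $\zeta(3)$ and $\beta(4)$ by Charlton, Gangl, Lai, Xu and Zhao [CGLXZ], owe their interest to Apéry's proof [A] that $\zeta(3)$ is irrational. The question behind the subject is whether the other odd zeta values and the even beta values are irrational too. For odd $s$, put
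$$N_s=\#\{i\in\{3,5,\dots,s\}:\ \zeta(i)\notin\mathbb Q\}.$$

**Previous results.** Ball and Rivoal [BR] proved $N_s\gg\log s$. Fischler, Sprang and Zudilin [FSZ], building on ideas of Zudilin and Sprang, proved $N_s\ge 2^{(1-o(1))\log s/\log\log s}$. Lai and Yu [LY] obtained $N_s\ge1.19\sqrt{s/\log s}$ for large $s$. In September 2026 Fauzan [Fa] posted a proof that $\zeta(5)$ is irrational. Using his Hankel determinant method, Fischler, Lai, Sprang and Zudilin [FLSZ] obtained the current record,
$$N_s\ge 2.78\sqrt{\frac{s\log\log s}{\log s}}\qquad(s\text{ large}).$$

For linear independence, Fischler [Fi1] proved that $1,\zeta(3),\dots,\zeta(s)$ span a $\mathbb Q$-vector space of dimension at least $0.21\sqrt{s/\log s}$ for large $s$. For gaps, the best asymptotic result I know is Zudilin's [Z]: for every odd $s$, one of $\zeta(s+2),\zeta(s+4),\dots,\zeta(8s-1)$ is irrational. For Dirichlet $L$-values, see [Fi2] and [M].

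**New results.** We improve the exponent in the count from $1/2$ to $2/3$, and the exponent in the gaps from $1$ to $2/3$.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for all large odd $s$,*
$$N_s\ \ge\ c\,\frac{s^{2/3}}{(\log s)^{1/3}}.$$

**Theorem 2.** *There are absolute constants $c,C>0$ such that, for all large integers $s$ and all integers $1\le h\le s$,*
$$\dim_{\mathbb Q}\operatorname{Span}_{\mathbb Q}\big(\{1\}\cup\{\zeta(i): i\text{ odd},\ s<i\le s+h\}\big)\ \ge\ c\,\frac{h^{3/2}}{s\sqrt{\log s}}.$$
*In particular, $\zeta(i)$ is irrational for some odd $i$ with $s<i\le s+Cs^{2/3}(\log s)^{1/3}$.*

The case $h=s$ recovers Fischler's bound up to the constant. We do not optimise constants.

Both theorems are the case $\chi=1$, $K=\mathbb Q$ of the next statement. For a Dirichlet character $\chi$, let $I_\chi=\{i\ge2:\chi(-1)=(-1)^{i+1}\}$.

**Theorem 3.** *Let $\chi$ be a Dirichlet character modulo $q\ge1$, and let $K\subset\mathbb C$ be a number field containing its values. There is $c=c(\chi,K)>0$ such that the following hold for all large integers $s$.*

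1. *There are at least $c\,s^{2/3}/(\log s)^{1/3}$ indices $i\in I_\chi$ with $i\le s$ and $L(i,\chi)\notin K$.*
2. *For integers $1\le h\le s$, the $K$-span of $1$ and the numbers $L(i,\chi)$ with $i\in I_\chi$, $s<i\le s+h$, has dimension at least $c\,h^{3/2}/(s\sqrt{\log s})$.*

The odd character modulo $4$ gives these results for $\beta(2),\beta(4),\beta(6),\dots$.

**The method.** Suppose that only $d$ odd zeta values up to $s$ are irrational. As in [FSZ] and [LY], they can be eliminated using Hurwitz zeta values with $O(d)$ different denominators. The constructions of [LY] and [FLSZ] use a single eliminating combination. A single polynomial must then vanish at about $d^2n$ rational points, where $n$ is the asymptotic parameter. This is the source of the square root.

We use about $d$ eliminating combinations at once, each with its own polynomial coefficient. Siegel's lemma then allows polynomials of degree $O(dn)$. The resulting linear forms are not explicit, so their non-vanishing needs a separate argument. We obtain it by isolating the first pole of the auxiliary function with a product of Chebyshev polynomials. This works when $s^2$ exceeds a constant times $d^3\log s$.

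The use of Siegel's lemma for zeta values, and denominator savings like Lemma 6(d) below, are due to Fischler [Fi1]. The Chebyshev argument is inspired by the bounds of Borwein, Erdélyi and Kós [BEK] for the order of vanishing at $1$ of polynomials with small coefficients. Besides standard algebra and complex analysis, the proof uses only Siegel's lemma, Markov's inequality and the prime number theorem.

## 2. The key theorem and its consequences

Fix a number field $K\subset\mathbb C$ and integers $Q\ge2$, $\sigma\ge1$. Put
$$\rho=\sigma Q^2,\qquad \Theta=\{\nu/\lambda:\ \nu\in\mathbb Z,\ 2\le\lambda\le Q,\ \gcd(\nu,\lambda)=1\}.$$
The set $\Theta$ is symmetric about $0$ and has at most $Q^2/2$ points between consecutive integers. Its points are at distance at least $Q^{-2}$ from each other and at least $1/Q$ from $\mathbb Z$.

For $\xi\in\Theta\cap(0,1)$ define the meromorphic function
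$$\Phi_\xi(t)=\sum_{\theta\in\xi+\mathbb Z}\operatorname{sgn}(\theta)\Big(\frac1{\theta-t}-\frac1\theta\Big).$$
Let $\mathcal F$ be the $K$-span of the derivatives $\Phi_\xi^{(r)}$, for all such $\xi$ and $0\le r<\sigma$. Thus $\dim_K\mathcal F\le\rho/2$.

**Theorem 4.** *Let $k\ge1$ be an integer, and let $\alpha$ be the dimension over $K$ of*
$$\mathcal F_k=\{u\in\mathcal F:\ u^{(v)}(0)\in K\text{ for }0\le v<k\}.$$
*Then, with a constant $C_K$ depending only on $K$,*
$$\alpha\le C_K\Big(\frac\rho k+\frac{\rho^2}{k^2}\Big)\log(\rho k).$$

**Deduction of Theorem 3.** Implied constants here depend only on $\chi$ and $K$. For a multiple $\lambda\ge2$ of $q$, put
$$\Psi_\lambda=\sum_{0<\nu<\lambda,\ \gcd(\nu,\lambda)=1}\chi(\nu)\,\Phi_{\nu/\lambda}.$$
Its poles are simple, and they are exactly the fractions with reduced denominator $\lambda$. Expanding at $0$ and pairing $\nu$ with $-\nu$ gives
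$$\Psi_\lambda(t)=2\sum_{i\in I_\chi}\lambda^i\prod_{p\mid\lambda}\big(1-\chi(p)p^{-i}\big)\,L(i,\chi)\,t^{i-1}.\tag{1}$$

*Part 1.* Let $J=\{i\in I_\chi: i\le s,\ L(i,\chi)\notin K\}$ and $d=\#J$. The $2d+1$ functions $\Psi_{2q},\Psi_{3q},\dots,\Psi_{(2d+2)q}$ have disjoint sets of poles, so they are linearly independent.

In a $K$-linear combination of them, require the coefficient of $t^{i-1}$ to vanish for each $i\in J$. By (1), these are $d$ linear conditions over $K$, and every solution has its first $s$ Taylor coefficients in $K$. So $\alpha\ge d+1$ for the parameters $Q=(2d+2)q$, $\sigma=1$, $k=s$. Since $d\le s$, Theorem 4 gives
$$d+1\ll\Big(\frac{(d+1)^2}{s}+\frac{(d+1)^4}{s^2}\Big)\log s.$$
Hence $d+1\gg s/\log s$ or $(d+1)^3\gg s^2/\log s$. Either alternative proves part 1 for large $s$.

*Part 2.* Let $\mathcal V$ be the span in question and $d=\dim_K\mathcal V\ge1$. If $d>h/4$ there is nothing to prove. Otherwise put $k=\lfloor h/(4d)\rfloor$, so that $k\ge1$ and $h/(8d)\le k\le h/4$.

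Consider the functions $\Psi_{2q}^{(r)}$ with $s\le r\le s+h-k$. There are at least $3h/4$ of them. They are linearly independent because their poles have different orders. By (1), their first $k$ Taylor coefficients lie in $\mathcal V$. The vanishing of these $k$ coefficients therefore imposes at most $dk\le h/4$ conditions on a $K$-linear combination.

So $\alpha\ge h/2$ for $Q=2q$ and $\sigma=2s$. Here $k\le\rho=8q^2s$, and Theorem 4 gives
$$h\ll\frac{s^2\log s}{k^2}\ll\frac{d^2s^2\log s}{h^2}.$$
This proves part 2. ∎

The rest of the paper proves Theorem 4.

## 3. Three lemmas

For $u\in\mathcal F$ and $\theta\in\Theta$, write the polar part of $u$ at $\theta$ as
$$\mathcal P_\theta u(t)=\sum_{r=1}^\sigma \frac{a_{\theta,r}(u)}{(t-\theta)^{r}}.$$

**Lemma 5.** *Let $u\in\mathcal F$.*

*(a) The number $\operatorname{sgn}(\theta)a_{\theta,r}(u)$ lies in $K$ and depends only on $r$ and on $\theta\bmod 1$. If $u\ne0$, then $u$ has a pole at some $\theta>0$.*

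*(b) For $j\in\mathbb Z$,*
$$u(t)=u(t-j)+2\sum_{\theta\in\Theta\text{ between }0\text{ and }j}\mathcal P_\theta u(t).$$

*(c) If $0<\delta\le1$ and $\operatorname{dist}(t,\Theta)\ge\delta$, then $|u(t)|\le C_u(1+|t|)^2\delta^{-\sigma}$, with $C_u$ independent of $t$ and $\delta$.*

*Proof.* The polar part of $\Phi_\xi^{(r)}$ at $\theta\in\xi+\mathbb Z$ is $\operatorname{sgn}(\theta)\,r!\,(\theta-t)^{-r-1}$. This gives (a).

By telescoping,
$$\Phi_\xi(t)-\Phi_\xi(t-j)=\sum_{\theta\in\xi+\mathbb Z}\frac{\operatorname{sgn}\theta-\operatorname{sgn}(\theta-j)}{\theta-t}.$$
The numerator is $2\operatorname{sgn}\theta$ for $\theta$ between $0$ and $j$, and is $0$ otherwise. Differentiating gives (b).

For (c), the inequality $|\theta|\le|\theta-t|(1+|t|/\delta)$ gives
$$|\Phi_\xi(t)|\le|t|\,(1+|t|/\delta)\sum_{\theta\in\xi+\mathbb Z}\theta^{-2}.$$
Cauchy's inequality on a circle of radius $\delta/2$ bounds the derivatives. ∎

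For $m\ge1$, let $\mathcal I_m$ be the set of integer-valued polynomials of degree at most $m$. These are the polynomials $R=\sum_{i=0}^m b_i\binom ti$ with $b_i\in\mathbb Z$. Put
$$\|R\|=\max_i|b_i|,\qquad D_m=\operatorname{lcm}(1,\dots,m),\qquad \Delta(m,E)=\gcd(m!,\,D_m^E).$$
We write $R[z_0,\dots,z_r]$ for the divided difference, with repeated nodes allowed. We write $\mathbb Z_{(p)}$ for the ring of rationals with denominator prime to $p$.

**Lemma 6.** *Let $R\in\mathcal I_m$.*

*(a) For $y>0$ and $t\in\mathbb C$, we have $|R(t)|\le\|R\|\,e^{m+y}\max(1,|t|/y)^m$. Consequently $|R^{(v)}(t)/v!|\le\|R\|\,e^{m+y+1}$ for $|t|\le y$ and $v\ge0$.*

*(b) If $p$ is prime and $z_0,\dots,z_r\in\mathbb Z_{(p)}$, then $D_m^r\,R[z_0,\dots,z_r]\in\mathbb Z_{(p)}$. If $r\le E$, then $\Delta(m,E)\,R[z_0,\dots,z_r]\in\mathbb Z_{(p)}$.*

*(c) For integers $\nu$ and $\lambda\ge1$, we have $\lambda^{2m}R(\nu/\lambda)\in\mathbb Z$.*

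*(d) For fixed $E\ge1$ and large $m$, we have $\log\Delta(m,E)\le m(\log E+2)$.*

*Proof.* (a) We have
$$\sum_{i=0}^m\Big|\binom ti\Big|\le\sum_{i=0}^m\binom{|t|+i-1}{i}=\binom{|t|+m}{m}\le e^m\Big(1+\frac{|t|}m\Big)^m,$$
and $1+|t|/m\le(1+y/m)\max(1,|t|/y)$. The bound for derivatives follows from Cauchy's inequality on a circle of radius $1$.

(b) By $p$-adic continuity, integer-valued polynomials map $\mathbb Z_{(p)}$ into itself. Let $P\in\mathbb Q[t]$ be any polynomial of degree at most $m$ with this property, and let $z\in\mathbb Z_{(p)}$. Newton's formula gives $P(t)=\sum_{i\le m}c_i\binom{t-z}{i}$ with $c_i\in\mathbb Z_{(p)}$. Hence
$$D_m\frac{P(t)-P(z)}{t-z}=\sum_{i=1}^m c_i\,\frac{D_m}{i}\binom{t-z-1}{i-1}$$
has the same property. Iterating proves the first assertion. Since $m!\,R\in\mathbb Z[t]$, we also have $m!\,R[z_0,\dots,z_r]\in\mathbb Z_{(p)}$. The second assertion follows.

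(c) If $p\nmid\lambda$, then $R(\nu/\lambda)\in\mathbb Z_{(p)}$. If $p\mid\lambda$, use $m!\,\lambda^mR(\nu/\lambda)\in\mathbb Z$ and $v_p(m!)\le m$.

(d) By the prime number theorem, the primes $p\le m/E$ contribute at most $E\,\pi(m/E)\log m=(1+o(1))m$. The other primes contribute at most
$$\sum_{m/E<p\le m}\frac{m\log p}{p-1}=m(\log E+o(1)).\qquad∎$$

The third lemma provides the non-vanishing.

**Lemma 7.** *Let $x\in\Theta$ be positive, let $M\ge1$ and $\ell\ge2$ be integers, and put $X=x(1+\ell^{-2})$. There is a real polynomial $V_0$ of degree at most $M+\rho x/\ell$ such that:*

*(a) $V_0(1/t)$ vanishes to order at least $\sigma$ at each $\theta\in\Theta$ with $x<|\theta|\le X$;*

*(b) $|V_0|\le1$ on $[-1/X,1/X]$;*

*(c) $|V_0(\pm1/x)|\ge\frac12\exp\big(M/\ell-2\rho x/\ell^2\big)$.*

*Proof.* Let $\theta_1<\dots<\theta_S$ be the points of $\Theta\cap(x,X]$, and put $Y=Q^2x/\ell^2$. The spacing of $\Theta$ gives $\theta_i-x\ge i/Q^2$, and hence $S\le Y$.

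Let $T_j$ be the Chebyshev polynomial defined by $T_j(\cos\phi)=\cos j\phi$. Let $\gamma=\cos(\pi/2\ell)$, the largest zero of $T_\ell$. Set
$$V_0(y)=T_M(Xy)\prod_{i=1}^S T_\ell(\gamma\theta_iy)^\sigma .$$
Its degree is $M+\sigma\ell S\le M+\rho x/\ell$. It is even or odd, and (a) and (b) are immediate.

The polynomial $T_\ell$ is convex on $[\gamma,\infty)$, and $T_\ell'(\gamma)=\ell/\sin(\pi/2\ell)$. So for $z\ge1$,
$$T_\ell(\gamma z)\ge\ell\cot\Big(\frac{\pi}{2\ell}\Big)(z-1)\ge\frac{\ell^2}{2}(z-1),$$
where we used $\tan\phi\le4\phi/\pi$ on $[0,\pi/4]$. Thus $T_\ell(\gamma\theta_i/x)\ge i/(2Y)$, and
$$\prod_{i=1}^ST_\ell(\gamma\theta_i/x)\ge\frac{S!}{(2Y)^S}\ge e^{-2Y}.$$
Finally, $1+\ell^{-2}\ge\cosh(1/\ell)$, so $T_M(X/x)\ge\cosh(M/\ell)$. Since $\sigma Y=\rho x/\ell^2$, this proves (c). ∎

## 4. Proof of Theorem 4

The case $k=1$ follows from $\alpha\le\rho/2$. Since $\alpha$ does not increase with $k$, we may assume that $k$ is even. We may also assume $\alpha\ge1$.

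Let $g=[K:\mathbb Q]$, and let $\mathcal O$ be the ring of integers of $K$. Choose a basis $u_1,\dots,u_\alpha$ of $\mathcal F_k$. By Lemma 5(a), the numbers $a_{\theta,r}(u_l)$ take finitely many values. After multiplying by a positive integer, we may therefore assume
$$a_{\theta,r}(u_l)\in\mathcal O\ \text{ for all }\theta,r,l,\qquad u_l^{(v)}(0)/v!\in\mathcal O\ \text{ for }0\le v<k.$$
Put
$$\mu=\lceil 2g\rho/\alpha\rceil\le3g\rho/\alpha,\qquad H=\mu\log(\rho k)\ge1.$$
It suffices to prove
$$\min(k,\,k^2/\rho)=O(H).\tag{2}$$
Indeed, $\alpha\le3g\rho\log(\rho k)/H$, so (2) implies the theorem.

**Conventions.** In this section, constants in $O(\cdot)$ depend only on $K$. We take an integer $x_0$ that is sufficiently large in terms of all the data $K,Q,\sigma,k,u_1,\dots,u_\alpha$. Thus, for $y\ge x_0$, any factor $Cy^{C}$ with $C$ depending on these data is absorbed into $e^{O(Hy)}$. Put
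$$m=\mu x_0,\qquad\Delta=\Delta(m,\sigma+k).$$
By Lemma 6(d),
$$Q^{2m}\Delta\le e^{O(Hx_0)}.\tag{3}$$

### Step 1. The auxiliary function

We look for a function
$$G=\sum_{l=1}^\alpha R_l\,u_l,\qquad R_l\in\mathcal I_m,$$
with no pole in $[-x_0,x_0]$. For $1\le r\le\sigma$, the coefficient of $(t-\theta)^{-r}$ in its Laurent expansion at $\theta\in\Theta$ is
$$A_{\theta,r}=\sum_{l=1}^\alpha\sum_{v=0}^{\sigma-r}a_{\theta,r+v}(u_l)\,\frac{R_l^{(v)}(\theta)}{v!}.\tag{4}$$
Lemma 6(b), with all nodes equal, shows that $\Delta R_l^{(v)}/v!\in\mathcal I_m$ for $v\le\sigma+k$. If $\lambda$ is the denominator of $\theta$, Lemma 6(c) then gives
$$\lambda^{2m}\Delta\,A_{\theta,r}\in\mathcal O.\tag{5}$$

Impose $\lambda^{2m}\Delta A_{\theta,r}=0$ for $|\theta|\le x_0$ and $1\le r\le\sigma$. In an integral basis of $\mathcal O$, these become at most $g\rho x_0$ linear equations with integer coefficients. By (3) and Lemma 6(a), those coefficients are at most $e^{O(Hx_0)}$ in absolute value. The unknowns are the $\alpha(m+1)\ge2g\rho x_0$ coefficients of the $R_l$ in the binomial basis.

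Siegel's lemma states that a homogeneous integer system in $n_0$ unknowns, with at most $n_0/2$ equations and coefficients bounded by $Z\ge1$, has a nonzero integer solution bounded by $n_0Z$. So there are $R_l\in\mathcal I_m$, not all zero, such that $G$ has no pole in $[-x_0,x_0]$ and
$$\|R_l\|\le e^{O(Hx_0)}.\tag{6}$$

*The function $G$ has at least one pole.* Let $m'=\max_l\deg R_l$, and let $c_l$ be the coefficient of $t^{m'}$ in $R_l$. Then $u=\sum c_lu_l\ne0$, so $a_{\theta,r}(u)\ne0$ for some $\theta>0$ and some $r$. By (4) and Lemma 5(a), the sequence $A_{\theta+\nu,r}$, for $\nu=0,1,2,\dots$, is a polynomial in $\nu$. Its coefficient of $\nu^{m'}$ is $a_{\theta,r}(u)$, so the sequence is not identically zero.

Let $\theta_*$ be a pole of $G$ of least absolute value, let $r_*$ be its order, and put
$$x=|\theta_*|>x_0.$$
All further parameters will be chosen in terms of $x$. We therefore need no upper bound for $x/x_0$.

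### Step 2. Three properties of $G$

**(G1)** *If $0<\delta\le1$ and $\operatorname{dist}(t,\Theta)\ge\delta$, then*
$$|G(t)|\le\delta^{-\sigma}e^{O(Hx)}\max(1,|t|/x)^{m+2}.$$

This follows from (6), Lemma 5(c) and Lemma 6(a).

**(G2)** *We have $|A_{\theta_*,r_*}|\ge e^{-O(Hx)}$.*

The corresponding number in (5) is a nonzero algebraic integer. All its conjugates are at most $e^{O(Hx)}$ in absolute value, by (3), (4), (6) and Lemma 6(a). Its norm is at least $1$ in absolute value, which gives (G2).

**(G3)** *For integers $|j|<x$ and $0\le v<k$, the number $\Delta\,G^{(v)}(j)/v!$ lies in $\mathcal O$. All its conjugates are at most $e^{O(Hx)}$ in absolute value.*

To prove this, use Lemma 5(b) to write
$$G(t)=\sum_lR_l(t)\,u_l(t-j)+2\sum_{\theta\in\Theta\text{ between }0\text{ and }j}E_\theta(t),\tag{7}$$
where
$$E_\theta(t)=\sum_{l,r}a_{\theta,r}(u_l)\frac{R_l(t)}{(t-\theta)^r}.\tag{8}$$
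After multiplication by $\Delta$, the first sum in (7) has its first $k$ Taylor coefficients at $j$ in $\mathcal O$. This is where we use the hypothesis $u_l\in\mathcal F_k$.

Now fix $\theta$ between $0$ and $j$, and fix a prime $p$. We show that $\Delta E_\theta^{(v)}(j)/v!$ lies in $\mathbb Z_{(p)}\mathcal O$.

* If $\theta\notin\mathbb Z_{(p)}$, then $1/(t-\theta)\in\mathbb Z_{(p)}[[t-j]]$. The claim follows from (8).

* Suppose $\theta\in\mathbb Z_{(p)}$. At $\theta$, the rational function $E_\theta$ has the same polar part as $G$. That polar part is zero, since $|\theta|<x$. So $E_\theta$ is the sum of the polynomial parts of the terms in (8):
$$E_\theta(t)=\sum_{l,r}a_{\theta,r}(u_l)\,R_l[\underbrace{\theta,\dots,\theta}_{r},t].$$
Its $v$-th Taylor coefficient at $j$ is obtained by replacing $t$ with $v+1$ copies of $j$. The resulting divided differences have order $r+v<\sigma+k$, so Lemma 6(b) gives the claim.

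Since $p$ was arbitrary, the integrality in (G3) follows.

For the size of the conjugates, expand (7) and (8) at $j$ and apply an embedding of $K$. This changes only the fixed numbers $a_{\theta,r}(u_l)$ and $u_l^{(v)}(0)$. There are at most $Q^2x$ values of $\theta$, and $|j-\theta|\ge1/Q$ for each. The bound follows from (3), (6) and Lemma 6(a).

### Step 3. Many sums of residues vanish

Put $B=1+\lceil2e^{4g+1}\rceil$, which depends only on $K$. Set
$$n=\lfloor x/B\rfloor\ge\frac{x}{2B},\qquad W(t)=\prod_{j=-n}^n(t-j),\qquad N=\frac k2(2n+1).$$
If $k<C_1H$, for a constant $C_1$ depending only on $K$, then (2) already holds. So we assume
$$k\ge C_1H,\tag{9}$$
with $C_1$ sufficiently large. Since $m\le Hx$ and $N\ge kx/(2B)$, this ensures $N\ge m+3$.

**Claim.** *For every $U\in\mathbb C[t]$ of degree less than $N$,*
$$\sum_{\theta\in\Theta,\ |\theta|\ge x}\operatorname{Res}_{t=\theta}\frac{U(t)G(t)}{W(t)^k}=0,\tag{10}$$
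*where the terms are grouped and summed by increasing $|\theta|$.*

*Proof.* Put
$$w(t)=\frac{(2n)!}{W(t)}=\sum_{j=-n}^n(-1)^{n-j}\binom{2n}{n+j}\frac1{t-j}.\tag{11}$$
For integers $0\le i\le2n$ and $k/2<\kappa\le k$, let $F(t)=\binom ti w(t)^\kappa$. Let $f_{j,v}$ be the coefficient of $(t-j)^{-v}$ in the Laurent expansion of $F$ at $j$. Consider
$$I=\sum_{j=-n}^n\operatorname{Res}_{t=j}FG=\sum_{j=-n}^n\sum_{v=1}^{\kappa}f_{j,v}\frac{G^{(v-1)}(j)}{(v-1)!}.$$
We first show that $I=0$.

Let $D=D_{2n}$ and $|j|\le n$. Every nonzero difference of two integers in $[-n,n]$ divides $D$. So (11) gives $Dy\,w(j+Dy)\in\mathbb Z[[y]]$. Lemma 6(b) gives $\binom{j+Dy}{i}\in\mathbb Z[y]$. Hence
$$D^{\kappa-v}f_{j,v}\in\mathbb Z\qquad(1\le v\le\kappa).$$
On the circle $|t-j|=1/2$ we have $|w(t)|\le2\cdot4^n$ by (11). Therefore $|f_{j,v}|\le(2\cdot4^n)^ke^{3n+1}$.

The prime number theorem gives $2\cdot4^nD\le e^{4n}$ for large $n$. By (G3), the number $z=D^k\Delta I$ thus lies in $\mathcal O$, and all its conjugates are at most $e^{4kn+O(Hx)}$ in absolute value.

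The number $z$ itself satisfies a better bound. The function $G$ is holomorphic on the closed disc $|t|\le\lfloor x\rfloor$. Its boundary circle is at distance at least $1/Q$ from $\Theta$ and has radius at least $Bn$. On this circle,
$$|w(t)|\le\frac{(2n)^{2n}}{((B-1)n)^{2n+1}}\le e^{-2(4g+1)n}.$$
Since $\kappa>k/2$, the residue theorem, (G1) and Lemma 6(a) give $|I|\le e^{-(4g+1)kn+O(Hx)}$. Hence $|z|\le e^{4kn-(4g+1)kn+O(Hx)}$. Multiplying by the bounds at the other $g-1$ embeddings yields
$$|\operatorname{Norm}_{K/\mathbb Q}z|\le e^{-kn+O(Hx)}.$$
By (9), this is less than $1$ when $C_1$ is large enough. So $z=0$ and $I=0$.

The polynomials $\binom tiW^{k-\kappa}$ have degrees $0,1,\dots,N-1$, each occurring once. By linearity, the residues of $UG/W^k$ at $-n,\dots,n$ sum to zero whenever $\deg U<N$.

Finally, integrate $UG/W^k$ over circles centred at $0$ with integer radii tending to infinity. By (G1), the integrand is at most a constant times $|t|^{m+1-N}\le|t|^{-2}$ on these circles. The integrals tend to zero, and (10) follows. ∎

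### Step 4. Isolating the first pole

Put
$$M=\lfloor N/2\rfloor\ge\frac{kx}{4B},\qquad \ell=1+\Big\lceil\frac{4\rho x}M\Big\rceil\ge2.$$
Then $\rho x/\ell\le M/4$. Take $X$ and $V_0$ from Lemma 7, and set
$$V(y)=(1-\theta_*y)^{r_*-1}(1+\theta_*y)^\sigma\,V_0(y).$$
Because $x_0$ is large, $\deg V\le2\sigma+5M/4<N$. So we may apply (10) to $U(t)=t^{N-1}V(1/t)$. For this choice,
$$\frac{U(t)G(t)}{W(t)^k}=V(1/t)\,\omega(t)\,G(t),\qquad
\omega(t)=\frac{t^{N-1}}{W(t)^k}=t^{-N-1}\prod_{j=1}^n\Big(1-\frac{j^2}{t^2}\Big)^{-k}.$$
The last formula shows that $|\omega(-x)|=\omega(x)>0$, and that
$$|\omega(\theta)|\le\omega(x)\,(x/|\theta|)^{N+1}\qquad(\theta\in\mathbb R,\ |\theta|\ge x).\tag{12}$$
Write $\mathcal R_\theta$ for the residue at $\theta$ in (10). There are three kinds of terms.

**The pole $\theta_*$.** The factor $(1-\theta_*/t)^{r_*-1}$ makes this pole simple. We have $2\rho x/\ell^2\le M/(2\ell)$, so (G2) and Lemma 7(c) give
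$$|\mathcal R_{\theta_*}|=|A_{\theta_*,r_*}|\,x^{1-r_*}\,2^\sigma\,|V_0(1/\theta_*)|\,\omega(x)\ \ge\ \omega(x)\exp\Big(\frac M{2\ell}-O(Hx)\Big).\tag{13}$$

**The other points with $x\le|\theta|\le X$.** At these points, which include $-\theta_*$, the function $V(1/t)$ vanishes to order at least $\sigma$. Hence $\mathcal R_\theta=0$.

**The points with $|\theta|>X$.** Let $\delta=N^{-2}$. Since $x_0$ is large, the circle $|t-\theta|=\delta$ is at distance $\delta$ from $\Theta$ and encloses no pole of the integrand other than $\theta$. We bound the three factors on this circle.

By Lemma 7(b), $|V|\le4^\sigma$ on $[-1/X,1/X]$. Markov's inequality states that $\max|P'|\le(\deg P)^2X\max|P|$ on this interval, for every polynomial $P$. Iterating it and using Taylor's formula at $1/\theta$ gives
$$|V(1/t)|\le4^\sigma\exp\big(N^2X\,|1/t-1/\theta|\big)\le4^\sigma e.$$

The ratio $\omega(t)/\omega(\theta)$ is a product of fewer than $3N$ factors $\big(1+\frac{t-\theta}{\theta-j}\big)^{\pm1}$, with $|\theta-j|\ge1$. Its absolute value is therefore at most $(1-\delta)^{-3N}=O(1)$.

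Since $N\le kx$, the factor $\delta^{-\sigma}$ in (G1) is absorbed into $e^{O(Hx)}$. Also $(1+\delta)^{m+2}=O(1)$. Hence $|G(t)|\le e^{O(Hx)}(|\theta|/x)^{m+2}$.

Combining these bounds with (12) and $N\ge m+3$, we obtain
$$|\mathcal R_\theta|\le\omega(x)\,e^{O(Hx)}\,(x/\theta)^2.$$
The sum of $(x/\theta)^2$ over $\theta\in\Theta$ with $|\theta|>X$ is $O(Q^2x)$. Therefore
$$\sum_{|\theta|>X}|\mathcal R_\theta|\le\omega(x)\,e^{O(Hx)}.\tag{14}$$

By (10), the residues sum to zero. So (13) and (14) force $M/\ell=O(Hx)$. On the other hand, $\ell\le2+4\rho x/M$ and $M\ge kx/(4B)$, so
$$\frac M\ell\ \ge\ \frac{M^2}{2M+4\rho x}\ \ge\ \min\Big(\frac M4,\frac{M^2}{8\rho x}\Big)\ \ge\ \frac{x}{128B^2}\,\min\Big(k,\frac{k^2}\rho\Big).$$
Dividing by $x$ proves (2). This completes the proof of Theorem 4, and hence of Theorems 1, 2 and 3. ∎
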